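\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\fold}{fold}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\LIM}{LIM}

\begin{document}

\title{Sub-Gaussian diffusions on self-affine carpets and sponges}
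\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct diffusions with sub-Gaussian heat kernel estimates on Bedford--McMullen carpets and sponges, whose contraction ratios depend on the coordinate direction. The dimension is arbitrary, no recurrence condition is imposed, and the only symmetries assumed are the coordinate reflections. Each coordinate of the process has its own walk dimension. Existence is governed by a number $\kappa$, defined through cut and short-circuited networks: there is such a diffusion if $\kappa<1$ and there is none if $\kappa>1$. For sponges of Menger type we obtain explicit conditions. In the plane they are necessary and sufficient.
\end{abstract}

\maketitle

\section{Introduction}

This article addresses the existence of a Brownian motion on self-affine sets
\begin{align}\label{eq:K}
K=\bigcup_{u\in D}F_u(K),\qquad F_u(x)=\Phi^{-1}(x+u),\qquad \Phi=\operatorname{diag}(m_1,\dots,m_d).
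\end{align}
Here $d\ge2$ and $m_1,\dots,m_d\ge3$ are integers, $D\subset\prod_i\{0,\dots,m_i-1\}$ is a set of $N$ digits, and $K\subset[0,1]^d$ is compact and nonempty. If all $m_i$ agree and $D$ has every symmetry of the cube, the problem was solved by Barlow and Bass \cite{BB89,BB99}. If the $m_i$ differ, the axes cannot be interchanged. There is then no a priori reason for electrical resistances in different directions to scale at the same rate. We show that the holes of $K$ force a common rate as long as the anisotropy stays below a threshold.

Three examples illustrate the results. First, divide a square into $5\times6$ rectangles, remove the central $1\times4$ block, and iterate. The limit set carries a sub-Gaussian diffusion in the sense of Definition \ref{def:diff} below. Second, remove the middle ninth of a square, but iterate along an $m_1\times m_2$ grid, where $m_1\le m_2$ are multiples of $3$. Such a diffusion exists if and only if $m_2/m_1<3/\sqrt7$. Third, iterate the generator of the Menger sponge along a $39\times39\times42$ grid. Again the diffusion exists, and here its spectral dimension exceeds $2$. See Section \ref{sec:examples} for the computations.

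\subsubsection*{An anisotropic metric}
The cells of $K$ become more and more eccentric, so Euclidean balls are not adapted to \eqref{eq:K}. We put $m=\min_i m_i$ and work with
\[
\varrho(x,y)=\max_{1\le i\le d}|x_i-y_i|^{\log m/\log m_i}.
\]
Metrics of this form are used for operators of direction-dependent order in \cite{CK20,CKW19}. Every $F_u$ is a similarity of ratio $1/m$ for $\varrho$. Let $\nu$ be the self-affine probability measure with equal weights, and let $B(x,r)$ denote $\varrho$-balls in $K$. Then $\nu(B(x,r))\asymp r^\alpha$ for $r\le1$, where $\alpha=\log N/\log m$.

\begin{definition}\label{def:diff}
We say that $K$ carries a sub-Gaussian diffusion if there are $\beta>1$ and a strongly local regular Dirichlet form $(\cE,\cF)$ on $L^2(K,\nu)$ with a continuous heat kernel such that, for all $t>0$ and $x,y\in K$,
\begin{align}\label{eq:HKE}
\begin{split}
p_t(x,y)&\le\frac{C}{\nu(B(x,t^{1/\beta}))}\exp\Big(-c\Big(\frac{\varrho(x,y)^\beta}{t}\Big)^{\frac1{\beta-1}}\Big),\\
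p_t(x,y)&\ge\frac{c}{\nu(B(x,t^{1/\beta}))}\qquad\text{if }\varrho(x,y)\le ct^{1/\beta}.
\end{split}
\end{align}
\end{definition}

\subsubsection*{Assumptions and main results}
Subsets of $\Z^d$ are regarded as nearest-neighbor graphs, and $[d]=\{1,\dots,d\}$. We call $D$ \emph{admissible} if the following three assumptions hold.

\begin{assumption}\label{ass:sym}
For every $i$, the reflection $u_i\mapsto m_i-1-u_i$ preserves $D$.
\end{assumption}

\begin{assumption}\label{ass:conn}
$D$ is connected. Any $u,u'\in D$ with $|u-u'|_\infty\le1$ are joined in $D$ by a path of length $|u-u'|_1$.
\end{assumption}

\begin{assumption}\label{ass:edges}
$D$ contains every digit $u$ for which $u_i\notin\{0,m_i-1\}$ for at most one $i$.
\end{assumption}

These are the usual conditions on generalized Sierpi\'nski carpets, with the invariance under permutations of the axes removed.

The criterion is stated on the graphs $W_0=\{0\}$, $W_{k+1}=\Phi^kD+W_k$. The \emph{$i$-faces} of $W_k$ are its subsets $\{x_i=0\}$ and $\{x_i=m_i^k-1\}$. A \emph{crossing set} is a connected subset of $W_k$ which meets both $i$-faces for some $i$. For a family $\cG$ of subsets of $W_k$, let
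\[
\Mod\cG=\min\big\{\|\xi\|^2 : \xi\ge0,\ \xi(\gamma)\ge1\text{ for all }\gamma\in\cG\big\},\qquad \xi(\gamma)=\sum_{x\in\gamma}\xi(x),
\]
where $\|\cdot\|$ is the $\ell^2$-norm. A \emph{domino} of depth $k$ is a set $W_k\cup(W_k+m_j^ke_j)$ with $j\in[d]$. For a function $f$ on a domino, $\Delta f$ is the difference of its means over the two halves. On any finite graph, $E(f)$ is the sum of $(f(x)-f(y))^2$ over all edges.

\begin{definition}\label{def:kappa}
Let $\emptyset\ne I\subset[d]$ and $l\ge1$. A function is $I$-constant if it takes equal values at the ends of every edge with direction in $I$.
\begin{itemize}
\item[(i)] The cut conductance $B_I(l)$ is the modulus of the family of crossing sets in $W_l$ on which $\max x_j-\min x_j\le1$ for every $j\notin I$.
\item[(ii)] The shorted resistance $S_I(l)$ is the smallest constant such that $|\Delta f|^2\le S_I(l)E(f)$ for all $I$-constant functions on all dominoes of depth $l$.
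\end{itemize}
We set
\[
\kappa=\max_{\emptyset\ne I\subsetneq[d]}\ \limsup_{l\to\infty}\big(B_I(l)S_I(l)\big)^{1/l}.
\]
\end{definition}

Thus $\kappa$ involves only $|I|$-dimensional slabs and networks in which the directions $I$ are collapsed. The first main result holds for all admissible patterns.

\begin{theorem}[Existence criterion]\label{thm:main}
Let $D$ be admissible.
\begin{itemize}
\item[(i)] If $\kappa<1$, then $K$ carries a sub-Gaussian diffusion $X$. Its form can be chosen invariant under the coordinate reflections and self-similar: a function $f\in C(K)$ belongs to $\cF$ if and only if all $f\circ F_u$ do, and then
\begin{align}\label{eq:selfsim}
\cE(f,f)=\mu^{-1}\sum_{u\in D}\cE(f\circ F_u,f\circ F_u),\qquad \mu=Nm^{-\beta}.
\end{align}
Moreover, for $x\in K$, $t\in(0,1]$ and $i\in[d]$,
\begin{align}\label{eq:walkdim}
\mathbb E^x|X^i_t-x_i|^2\asymp t^{2/\beta_i},\qquad \beta_i=\frac{\log(N/\mu)}{\log m_i}.
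\end{align}
\item[(ii)] If $\kappa>1$, then $K$ carries no sub-Gaussian diffusion, self-similar or not.
\end{itemize}
\end{theorem}

The second main result makes the criterion explicit. Let $1\le p\le d-1$, and let $H_i\subset\{1,\dots,m_i-2\}$ be nonempty and invariant under $a\mapsto m_i-1-a$. A coordinate $u_i$ is called \emph{inner} if $u_i\in H_i$. We say that $D$ is of \emph{Menger type} if it consists of all digits with at most $p$ inner coordinates. For $i\in J\subset[d]$ we define
\begin{align}\label{eq:c}
c_i(J)=\sum_z\Big(\sum_{a=0}^{m_i-1}\frac1{t(z,a)}\Big)^{-1},\qquad t(z,a)=\#\{u\in D: u_{J^c}=z,\ u_i=a\}.
\end{align}
The outer sum runs over all values $z$ of the coordinates outside $J$. It has one term if $J=[d]$, and a term is $0$ if some $t(z,a)$ vanishes.

\begin{theorem}[Sponges of Menger type]\label{thm:menger}
Let $D$ be of Menger type. Then $D$ is admissible, and the following holds.
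\begin{itemize}
\item[(i)] If $c_i(I)<c_j(I\cup\{j\})$ whenever $i\in I\subset[d]$ and $j\notin I$, then $\kappa<1$.
\item[(ii)] If $K$ carries a sub-Gaussian diffusion, then $\mu=Nm^{-\beta}$ satisfies
\[
\max_i c_i(\{i\})<\mu\le\min_j c_j([d]).
\]
\end{itemize}
\end{theorem}

For $d=2$ the two parts match.

\begin{corollary}\label{cor:plane}
Let $d=2$, let $D$ be the complement of $H_1\times H_2$, and put $h_i=\#H_i$. Then $K$ carries a sub-Gaussian diffusion if and only if
\[
\frac{m_2-h_2}{m_1}\Big(\frac{m_2-h_2}{m_1}+\frac{h_2}{m_1-h_1}\Big)<1
\quad\text{and}\quad
\frac{m_1-h_1}{m_2}\Big(\frac{m_1-h_1}{m_2}+\frac{h_1}{m_2-h_2}\Big)<1 .
\]
\end{corollary}

\begin{remark}
The non-existence statements refer to the metric $\varrho$ and the measure $\nu$. Theorem \ref{thm:main} does not decide the case $\kappa=1$. For $d\ge3$ there is a gap between the two explicit conditions in Theorem \ref{thm:menger}. Uniqueness of the diffusion is not discussed.
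\end{remark}

\subsubsection*{Related literature}
The sets \eqref{eq:K} were introduced by Bedford \cite{Bed84} and McMullen \cite{McM84}; see \cite{KP96} for $d\ge3$. On self-similar carpets with full cubic symmetry, Brownian motion is constructed in \cite{BB89,KZ92,BB99}, and its uniqueness is proved in \cite{BBKT10}. The strategy of comparing a crossing conductance with a resistance between cell averages is due to Kusuoka and Zhou \cite{KZ92}. Kigami \cite{Kig23} developed it into the theory of conductive homogeneity, which yields diffusions on further self-similar sets of conformal dimension less than two. Carpets with cells off the grid and polygon carpets are treated in \cite{CQ21a,CQ23,CQW22}. An example of non-existence is given in \cite{CQ21b}.

Recently, Eriksson-Bique \cite{EB26} proved that doubling, a Poincar\'e inequality and a capacity bound imply \eqref{eq:HKE}. The preprint \cite{PI26} proves Poincar\'e inequalities on generalized Sierpi\'nski carpets and combines them with \cite{EB26} to construct the Barlow--Bass process analytically. Section \ref{sec:diffusion} takes the same route from functional inequalities to heat kernels. All these constructions concern sets built from similarities. To our knowledge, no sub-Gaussian diffusion had been constructed on an infinitely ramified set \eqref{eq:K} with unequal $m_i$.

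That holes reduce anisotropy was observed in \cite{BHHW97}, for anisotropic conductivities on the standard carpet; see \cite{CCQ26} for recent progress. There the fully symmetric diffusion is known to exist beforehand. For finitely ramified sets, Sabot \cite{Sab97} decides existence by comparing cut and shorted networks, and Theorem \ref{thm:main} is an infinitely ramified counterpart of that principle. Folding of paths is used in \cite{BB99}, and together with combinatorial modulus in \cite{BK13}.

\subsubsection*{Outline}
Section \ref{sec:prel} collects facts on the graphs $W_k$. In Section \ref{sec:average} we compare the mean of a function with its average over a random crossing set. Section \ref{sec:iteration} contains the iteration which replaces the missing symmetries. Theorem \ref{thm:main} is proved in Section \ref{sec:diffusion} and Theorem \ref{thm:menger} in Section \ref{sec:menger}. Section \ref{sec:examples} is devoted to examples.

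\section{Preliminaries}\label{sec:prel}

From now on $D$ is admissible. Constants $c,C$ may change from line to line but never depend on the depths $k,l,n$. Further dependence is shown by a subscript. The mean and variance of a function on a finite set, for the uniform probability, are denoted by $\langle f\rangle$ and $\Var f$. We put $|\nabla f|(x)=\sum_{y\sim x}|f(x)-f(y)|$. Then $\||\nabla f|\|^2\le4dE(f)$, and the oscillation of $f$ on a connected set $\gamma$ is at most $|\nabla f|(\gamma)$.

\subsection{Blocks, shadows and folding}
We identify $w=\sum_{n=1}^k\Phi^{k-n}u_n\in W_k$ with its digit string $(u_1,\dots,u_k)\in D^k$. We write $F_w(x)=\Phi^{-k}(x+w)$ and $K_w=F_w(K)$. These cells have measure $N^{-k}$ and overlap in null sets.

The graph $W_{l+k}$ is the disjoint union of the \emph{blocks} $\Phi^kv+W_k$, $v\in W_l$. The \emph{shadow} map $\sh_l:W_{l+k}\to W_l$ sends each block to its label $v$. For a function $f$ on $W_{l+k}$, let $f_l(v)$ be its mean over the block $v$. The same notation is used for dominoes.

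The map $\fold_k:\Z^d\to\Z^d$ acts on the $i$-th coordinate by the $2m_i^k$-periodic function equal to $\min\{a,2m_i^k-1-a\}$ for $0\le a<2m_i^k$. It preserves connectedness. By Assumption \ref{ass:sym} it maps every block of depth $k$ isomorphically onto $W_k$.

\begin{lemma}\label{lem:geom}
The graphs $W_k$ and all dominoes are connected. Let $w,w'\in W_k$. If $|w-w'|_\infty\le1$, they are joined by a path of length $|w-w'|_1$. If $|w-w'|_\infty\le L$, they are joined by a path of length at most $C_L$.
\end{lemma}

\begin{proof}
$W_k$ contains the corners of its bounding box. Hence neighboring blocks are joined by an edge, and connectedness follows by induction.

Let $|w-w'|_\infty\le1$, and let $u,u'$ be the first digits. If $u_i\ne u'_i$, a unit step from $w$ towards $w'$ in direction $i$ moves $u$ one step towards $u'$ and reflects all other digits. By Assumptions \ref{ass:sym} and \ref{ass:conn}, these steps can be taken inside $W_k$ in a suitable order. Afterwards both points lie in the same block of depth $k-1$, and we use induction. For the last claim, apply this to the labels of the blocks of depth $n$, where $n$ is minimal with $m^n\ge L$. The case $k\le n$ is trivial.
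\end{proof}

\subsection{Moduli and resistances}
Modulus is monotone and subadditive. We use its probabilistic interpretation, see \cite{AP16}: every nonempty family $\cG$ of nonempty sets has a random element $\gamma$ with
\begin{align}\label{eq:dual}
\mathbb E\,\xi(\gamma)\le\|\xi\|\,(\Mod\cG)^{-1/2}\qquad\text{for all }\xi\ge0 .
\end{align}
Indeed, let $\eta=\mathbb E\mathbf 1_\gamma$ have least norm in the convex hull of the indicator functions. Then $\eta(\gamma')\ge\|\eta\|^2$ for all $\gamma'\in\cG$, so $\Mod\cG\le\|\eta\|^{-2}$, and \eqref{eq:dual} follows from the Cauchy--Schwarz inequality.

We need the following quantities.
\begin{itemize}
\item $M_k$ is the modulus of all crossing sets in $W_k$.
\item $A_I(k)$, for $\emptyset\neq I\subset[d]$, is the modulus of the connected subsets of $W_k$ that meet both $i$-faces for \emph{every} $i\in I$.
\item $R_k$ is the smallest constant with $|\Delta f|^2\le R_kE(f)$ for all $f$ on all dominoes of depth $k$.
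\item $P_i(k)$ is the least energy per period of a function $f$ on $W_k+\Z m_i^ke_i$ with $f(\cdot+m_i^ke_i)=f+1$.
\end{itemize}
Clearly $0<A_I(k)\le M_k\le\sum_iA_{\{i\}}(k)$. The central quantity is
\[
Q_k=M_kR_k .
\]

\begin{lemma}[Refinement]\label{lem:refine}
For every $g:W_l\to[0,\infty)$ there is $\xi:W_{l+k}\to[0,\infty)$ with $\|\xi\|^2\le CM_k\|g\|^2$ and the following property. If $\gamma\subset W_{l+k}$ is connected and $\sh_l\gamma$ has $\ell^\infty$-diameter at least $2$, then $\xi(\gamma)\ge g(\sh_l\gamma)$.
\end{lemma}

\begin{proof}
Let $\xi_k$ be optimal for $M_k$, and put
\[
\xi(x)=\xi_k(\fold_kx)\sum_{|w-\sh_lx|_\infty\le2}g(w).
\]
The norm bound is clear. Let $w\in\sh_l\gamma$. There is a connected set $\gamma_w\subset\gamma$ whose shadow has diameter at least $2$ and lies within distance $2$ of $w$. One takes $\gamma$ itself if possible, and otherwise a path from the block $w$, stopped when its shadow reaches distance $2$. The set $\gamma_w$ traverses a whole layer of blocks, so $\fold_k\gamma_w$ is a crossing set. Hence the coefficient of $g(w)$ in $\xi(\gamma)$ is at least $1$.
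\end{proof}

The next estimates are of Kusuoka--Zhou type, compare \cite{KZ92,Kig23}.

\begin{lemma}\label{lem:basic}
For all $k,l\ge0$ and $i\in[d]$:
\begin{itemize}
\item[(i)] $M_{l+k}\le CM_lM_k$ and $M_k\le(N/m^2)^k$.
\item[(ii)] $E(f_l)\le2dR_kE(f)$ for $f$ on $W_{l+k}$ or on a domino of depth $l+k$. In particular, $R_{l+k}\le2dR_lR_k$.
\item[(iii)] $(2R_k)^{-1}\le P_i(k)\le CA_{\{i\}}(k)$. In particular, $Q_k\ge c$.
\item[(iv)] If $\sup_kQ_k<\infty$, there is $\mu\in(0,N/m^2]$ with $M_k\asymp\mu^k$ and $R_k\asymp\mu^{-k}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $l\ge1$ apply Lemma \ref{lem:refine} to an optimal weight for $M_l$. For the second bound use the constant weight $m^{-k}$.

(ii) Each edge between labels corresponds to a domino of depth $k$. Each edge of the fine graph lies in at most $2d$ of these.

(iii) A competitor for $P_i(k)$ has $|\Delta f|=1$ on a domino, which gives the lower bound. Let $\xi$ be optimal for $A_{\{i\}}(k)$. Put $f(x)=1\wedge\min\xi(\gamma)$, the minimum being over paths from the lower $i$-face to $x$. Then $f\le\xi$ on the lower face, $f=1$ on the upper face, and $|f(x)-f(y)|\le\xi(x)+\xi(y)$ for $x\sim y$. The extension with $f(\cdot+m_i^ke_i)=f+1$ has energy at most $C\|\xi\|^2$ per period.

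(iv) By Fekete's lemma the limits $\mu=\lim M_k^{1/k}$ and $\mu'=\lim R_k^{1/k}$ exist, and $M_k\ge c\mu^k$, $R_k\ge c(\mu')^k$. Since $c\le Q_k\le C$, we have $\mu\mu'=1$, and the upper bounds follow.
\end{proof}

For $w\in W_n$ let $\hat w=\sh_{n-1}w$. The Poincar\'e inequality on the finite connected graph $D$ and Lemma \ref{lem:basic}(ii) give, for $f$ on $W_k$ and $1\le n\le k$,
\begin{align}\label{eq:increments}
\sum_{w\in W_n}\big(f_n(w)-f_{n-1}(\hat w)\big)^2\le CE(f_n)\le CR_{k-n}E(f).
\end{align}

\subsection{A characterization of heat kernel estimates}
The following result is \cite[Theorem 1.1]{EB26}, which builds on \cite[Theorem 4.5]{KM23}. The metric need not be geodesic.

\begin{theorem}[Eriksson-Bique]\label{thm:EB}
Consider a strongly local regular Dirichlet form $(\cE,\cF)$, with energy measure $\Gamma$, on a complete connected metric space with a doubling Radon measure $\nu$ of full support. Let $\beta>1$. Then \eqref{eq:HKE} is equivalent to the parabolic Harnack inequality with exponent $\beta$. It is also equivalent to the validity of the following two conditions, with constants $C,\Lambda\ge1$, for all balls $B=B(x,r)$ of radius at most twice the diameter.
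\begin{itemize}
\item[(PI)] $\inf_{a\in\R}\int_B|f-a|^2\,d\nu\le Cr^\beta\,\Gamma(f)(B(x,\Lambda r))$ for all $f\in\cF$.
\item[(Cap)] There is a continuous $\varphi\in\cF$, equal to $1$ on $B$ and to $0$ outside $B(x,2r)$, with $\cE(\varphi,\varphi)\le C\nu(B)r^{-\beta}$.
\end{itemize}
\end{theorem}

The parabolic Harnack inequality implies H\"older continuity of caloric functions, see \cite{BGK12}. Together with \eqref{eq:HKE}, this gives $\theta>0$ such that
\begin{align}\label{eq:holder}
|p_t(x,y)-p_t(x,y')|\le\frac{C}{\nu(B(x,t^{1/\beta}))}\Big(\frac{\varrho(y,y')}{t^{1/\beta}}\Big)^\theta .
\end{align}

\section{An inequality for averages over crossing sets}\label{sec:average}

In this section we show that a large value of $A_I(k)$ allows us to short-circuit the directions in $I$. Single points may have very small capacity, so we use averages instead of point values. Fix $\lambda\in[\frac12,1)$ and set
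\[
q_k=\max_{0\le n\le k}\lambda^nQ_{k-n}.
\]

\begin{lemma}\label{lem:average}
Let $\emptyset\ne I\subset[d]$ and $k\ge0$. There is a probability measure $\pi$ on $W_k$ with the following properties.
\begin{itemize}
\item[(i)] $|\pi(f)-\langle f\rangle|^2\le Cq_kA_I(k)^{-1}E(f)$ for all $f$ on $W_k$.
\item[(ii)] Let $\pi_v$ be the measure on the block $\Phi^kv+W_k$ that folds onto $\pi$. If $v'=v+e_i$ with $i\in I$, then $|\pi_v(f)-\pi_{v'}(f)|^2\le CA_I(k)^{-1}E(f)$ for all $f$ on the union of the two blocks.
\end{itemize}
\end{lemma}

\begin{proof}
Write $A=A_I(k)$, and let $\gamma$ be the random set from \eqref{eq:dual} for the family defining $A$. Fix $i_0\in I$. The coordinate $x_{i_0}$ takes all of its $m_{i_0}^k$ values on $\gamma$. Select one point of $\gamma$ for each value, and let $\pi$ be the expectation of the uniform distribution on these points.

(ii) The copies of $\gamma$ in the two blocks are mirror images, and both meet the common face. Their union is therefore connected. The oscillation of $f$ on it is at most the sum of $|\nabla f|$ over both copies. Take expectations and use \eqref{eq:dual}.

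(i) Let $1\le n\le k$ and $g(w)=\mathbb P(w\in\sh_n\gamma)$ for $w\in W_n$. With $\xi$ from Lemma \ref{lem:refine},
\[
\|g\|^2=\mathbb E\,g(\sh_n\gamma)\le\mathbb E\,\xi(\gamma)\le C(M_{k-n}/A)^{1/2}\|g\| .
\]
A block of depth $k-n$ contains at most $m_{i_0}^{k-n}$ selected points. Hence the image $\pi^{(n)}$ of $\pi$ under $\sh_n$ satisfies $\pi^{(n)}\le m^{-n}g$, and so
\[
\|\pi^{(n)}\|\le Cm^{-n}(M_{k-n}/A)^{1/2}.
\]
By telescoping and \eqref{eq:increments},
\begin{align*}
|\pi(f)-\langle f\rangle|&=\Big|\sum_{n=1}^k\sum_{w\in W_n}\pi^{(n)}(w)\big(f_n(w)-f_{n-1}(\hat w)\big)\Big|\\
&\le C\Big(\frac{E(f)}{A}\Big)^{1/2}\sum_{n=1}^km^{-n}Q_{k-n}^{1/2}.
\end{align*}
Since $Q_{k-n}\le2^nq_k$ and $m\ge3$, the last sum is at most $Cq_k^{1/2}$.
\end{proof}

\begin{proposition}\label{prop:R}
For $\emptyset\ne I\subset[d]$, $k\ge0$ and $l\ge1$,
\[
R_{l+k}\le\frac{C\big(S_I(l)+N^{-l}\big)q_k+C_l}{A_I(k)} .
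\]
\end{proposition}

\begin{proof}
Write $A=A_I(k)$. Let $f$ be defined on a domino of depth $l+k$, with $E(f)=1$. On the corresponding domino of depth $l$ put $G(v)=\pi_v(f)$. Applying Lemma \ref{lem:average}(i) in each block gives $\|G-f_l\|^2\le Cq_k/A$. Since $R_k\le q_k/M_k\le q_k/A$, Lemma \ref{lem:basic}(ii) yields
\[
E(G)\le2E(f_l)+C\|G-f_l\|^2\le Cq_k/A .
\]
Consider the subgraph formed by the edges with direction in $I$. Let $\tilde G$ be obtained by averaging $G$ over each of its components. Then $\tilde G$ is $I$-constant, and $\|G-\tilde G\|^2\le C_l/A$ by Lemma \ref{lem:average}(ii). Therefore
\[
|\Delta G|^2\le2S_I(l)E(\tilde G)+C_l/A\le\big(CS_I(l)q_k+C_l\big)/A .
\]
Finally, $\Delta f=\Delta f_l$ and $|\Delta f_l-\Delta G|^2\le2N^{-l}\|G-f_l\|^2$.
\end{proof}

\section{Iteration over scales}\label{sec:iteration}

We now bound $Q_k$. The next lemma shows that only sets $I$ with large $A_I(k)$ contribute to the growth of $M_k$. These are the sets for which Proposition \ref{prop:R} is effective.

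\begin{lemma}\label{lem:M}
For $k\ge0$ and $l\ge1$,
\[
M_{l+k}\le\sum_{\emptyset\ne I\subset[d]}\min\big\{CB_I(l)M_k,\ N^lA_I(k)\big\}.
\]
\end{lemma}

\begin{proof}
For a crossing set $\gamma\subset W_{l+k}$, let $I(\gamma)$ consist of the directions $i$ with $\max x_i-\min x_i\ge2$ on $\sh_l\gamma$. This set is nonempty. Consider the family of all $\gamma$ with $I(\gamma)=I$. Their shadows belong to the family defining $B_I(l)$, so by Lemma \ref{lem:refine} its modulus is at most $CB_I(l)M_k$. Moreover, $\fold_k\gamma$ meets both $i$-faces for every $i\in I$. Composing an optimal weight for $A_I(k)$ with $\fold_k$ gives the bound $N^lA_I(k)$. Now use subadditivity.
\end{proof}

\begin{theorem}\label{thm:Q}
If $\kappa<1$, then $\sup_kQ_k<\infty$.
\end{theorem}

\begin{proof}
Choose $\lambda\in[\frac12,1)$ with $\lambda>\kappa$. We have $S_{[d]}(l)=0$ and $N^{-l}B_I(l)\le N^{-l}M_l\le m^{-2l}$. Hence
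\begin{align}\label{eq:BS}
B_I(l)\big(S_I(l)+N^{-l}\big)\le C\lambda^l\qquad\text{for all }\emptyset\ne I\subset[d],\ l\ge1 .
\end{align}
By Assumption \ref{ass:edges}, $W_l$ contains a full line in each direction. Thus $B_I(l)\ge m_i^{-l}\ge N^{-l}$ for $i\in I$.

\textbf{Step 1:} Let $\delta\in(0,1/d]$ and $L\ge1$. Assume that none of the ratios $A_I(k)/M_k$ lies in $[\delta N^{-2L},\delta)$. We claim that
\begin{align}\label{eq:step}
q_{k+L}\le\delta^{-1}\big(C_*\lambda^Lq_k+C_L\big),
\end{align}
where $C_*\ge1$ is independent of $\delta$, $L$ and $k$.

At least one $I$ satisfies $A_I(k)\ge\delta M_k$, because $M_k\le\sum_iA_{\{i\}}(k)$. Given $1\le l\le L$, choose among these sets one that maximizes $B_I(l)$. Every $J$ with $A_J(k)<\delta M_k$ satisfies
\[
N^lA_J(k)\le N^{-l}M_k\le B_I(l)M_k .
\]
Lemma \ref{lem:M} therefore gives $M_{k+l}\le CB_I(l)M_k$. We multiply this with the bound of Proposition \ref{prop:R} for the same $I$. By \eqref{eq:BS},
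\[
Q_{k+l}\le\delta^{-1}\big(C_*\lambda^lq_k+C_l\big),\qquad 1\le l\le L .
\]
Since $q_{k+L}$ is the maximum of $\lambda^Lq_k$ and the numbers $\lambda^{L-l}Q_{k+l}$, the claim follows.

\textbf{Step 2:} Let $\delta_0=1/d$. For $s=0,\dots,2^d-1$ choose $L_s\ge1$ with $C_*\lambda^{L_s}\le\delta_s/2$, and put $\delta_{s+1}=\delta_sN^{-2L_s}$. These numbers do not depend on $k$. The $2^d$ intervals $[\delta_{s+1},\delta_s)$ are disjoint, and there are only $2^d-1$ ratios $A_I(k)/M_k$. So for every $k$, Step 1 applies for some $s$, and
\[
q_{k+L_s}\le\tfrac12q_k+C .
\]
Starting from $k=0$, we see that $q_k$ is bounded along a sequence with bounded gaps. As $Q_k\le q_k$ and $Q_{k+1}\le CQ_k$ by Lemma \ref{lem:basic}, the proof is complete.
\end{proof}

\section{Existence of the diffusion}\label{sec:diffusion}

In this section we prove that $K$ carries a sub-Gaussian diffusion if and only if $Q_k$ is bounded. For $f\in L^2(K,\nu)$ and $w\in W_k$ we write $f_k(w)=\int f\circ F_w\,d\nu$. Quadratic forms are written with one argument.

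\subsection{Continuous functions of finite energy}
In this subsection and the next we assume $\sup_kQ_k<\infty$. Let $\mu$ be as in Lemma \ref{lem:basic}(iv), and define $\beta\ge2$ by $m^\beta=N/\mu$. By orthogonality of the increments in \eqref{eq:increments}, every $f$ on $W_k$ satisfies
\begin{align}\label{eq:discretePI}
\Var f\le C\sum_{n=1}^kN^{-n}R_{k-n}E(f)\le C\mu^{-k}E(f).
\end{align}
For functions on $K$ we set
\[
[f]^2=\sup_k\mu^{-k}E(f_k),\qquad \cC=\{f\in C(K):[f]<\infty\}.
\]

\begin{lemma}\label{lem:separate}
$\cC$ separates the points of $K$.
\end{lemma}

\begin{proof}
Since $0\in D$, the graphs $W_k$ increase to a graph $W_\infty$. Let $\tilde K\subset\R^d$ be the union of the unit segments between its neighbors. We equip $\tilde K$ with length measure, the form $\int|f'|^2$, and
\[
\tilde\varrho(x,y)=\max_i\psi_i(|x_i-y_i|),\qquad
\psi_i(s)=\begin{cases}s^{2/\beta},&s\le1,\\ s^{\log m/\log m_i},&s\ge1.\end{cases}
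\]
This is a metric, because $\psi_i$ increases and $\psi_i(s)/s$ does not. Balls have volume comparable to $r^{\beta/2}$ for $r\le1$ and to $r^\alpha$ for $r\ge1$. We verify (PI) and (Cap).

For $r\le10$, balls are comparable to Euclidean balls of radius $r^{\beta/2}$. Both conditions then follow from the one-dimensional Poincar\'e inequality, Lemma \ref{lem:geom} and Lipschitz cut-off functions.

For $r>10$ choose $k$ with $m^k\le r/10<m^{k+1}$. The ball $B(x,2r)$ meets boundedly many blocks of depth $k$. By Lemma \ref{lem:geom} they are joined by chains of blocks of bounded length. Thus (PI) follows from \eqref{eq:discretePI} and $R_k\le C\mu^{-k}$, since $N^k\mu^{-k}\asymp r^\beta$. Next, apply Lemma \ref{lem:refine} to the indicator function of these blocks. The resulting weight has $\|\xi\|^2\le C\mu^k\asymp r^{\alpha-\beta}$, and $\xi(\gamma)\ge1$ for every path from $B(x,r+1)$ to the complement of $B(x,2r-1)$. Let $\varphi=1$ at the vertices of $B(x,r+1)$. At any other vertex $y$ let $\varphi(y)=(1-\min\xi(\gamma))_+$, the minimum being over paths from that ball to $y$. Linear interpolation gives (Cap).

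By Theorem \ref{thm:EB}, the heat kernel $\tilde p$ of $\tilde K$ satisfies \eqref{eq:HKE} and \eqref{eq:holder}. Let $x\ne y$ be points of $K$, lying in cells with labels $x_k,y_k\in W_k$. For $\eps>0$ and large $k$ put
\[
t=(\eps m^k)^\beta,\qquad g^{(k)}=t^{\alpha/\beta}\,\tilde p_t(x_k,\cdot)\big|_{W_k}.
\]
Then $0\le g^{(k)}\le C$ and $g^{(k)}(x_k)\ge c$. Since $m^{-k}\tilde\varrho(x_k,y_k)\to\varrho(x,y)$, we can fix $\eps$ so that $g^{(k)}(y_k)\le c/2$ for large $k$. By the spectral theorem,
\[
E(g^{(k)})\le Ct^{2\alpha/\beta-1}\,\tilde p_t(x_k,x_k)\le C_\eps\mu^k .
\]
Regard the $g^{(k)}$ as step functions on $K$. By \eqref{eq:holder} and the Arzel\`a--Ascoli argument, a subsequence converges uniformly to some $f\in C(K)$, and $f(x)\ne f(y)$. Lemma \ref{lem:basic}(ii) gives $E(g^{(k)}_n)\le C_\eps\mu^n$ for $n\le k$. Hence $[f]<\infty$.
\end{proof}

\subsection{Construction of the form}
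From Lemma \ref{lem:basic}(ii) and \eqref{eq:discretePI} we obtain
\begin{align}\label{eq:mono}
[f]^2\le C\liminf_{k\to\infty}\mu^{-k}E(f_k),\qquad \Var_\nu f\le C[f]^2 .
\end{align}
Since $\sum_{w\in W_l}E((f\circ F_w)_k)\le E(f_{l+k})$, the first inequality implies
\begin{align}\label{eq:split}
\sum_{w\in W_l}[f\circ F_w]^2\le C\mu^l[f]^2 .
\end{align}
Consider the quadratic forms
\[
\mathcal D_k(f)=\mu^{-k}\sum_{v\sim v'}\iint\big(f(F_vx)-f(F_{v'}y)\big)^2\,\nu(dx)\nu(dy),
\]
where the sum runs over the edges of $W_k$. Each double integral equals $(f_k(v)-f_k(v'))^2$ plus two variances. Hence $\mu^{-k}E(f_k)\le\mathcal D_k(f)\le C[f]^2$. It follows that normal contractions increase $[\,\cdot\,]$ at most by a constant factor, and that $\cC$ is an algebra and a lattice. By Lemma \ref{lem:separate} and the Stone--Weierstrass theorem, $\cC$ is dense in $C(K)$.

\begin{lemma}[Gluing]\label{lem:glue}
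Let $f\in C(K)$ and $f\circ F_w\in\cC$ for all $w\in W_l$. Then, for $k\ge l$ and $v\sim v'$ in $W_k$,
\begin{align}\label{eq:glue}
|f_k(v)-f_k(v')|^2\le C\big([f\circ F_v]^2+[f\circ F_{v'}]^2\big).
\end{align}
Moreover, $[f]^2\le C\mu^{-l}\sum_{w\in W_l}[f\circ F_w]^2$.
\end{lemma}

\begin{proof}
Let $v'=v+e_j$, and let $s_j$ be the reflection $x_j\mapsto1-x_j$. The function $g=f\circ F_v-f\circ F_{v'}\circ s_j$ belongs to $\cC$ and vanishes on $\{x_j=1\}$. Thus $g^\eps=\operatorname{sgn}(g)(|g|-\eps)_+$ vanishes near this face. For large $n$, the extension of $g^\eps_n$ by zero to a domino has energy $E(g^\eps_n)$. Hence
\[
\Big|\int g^\eps\,d\nu\Big|^2\le R_nE(g^\eps_n)\le C[g]^2 .
\]
Letting $\eps\to0$ gives \eqref{eq:glue}. Summing over the edges of $W_k$ and applying \eqref{eq:split} to each $f\circ F_w$, we get $E(f_k)\le C\mu^{k-l}\sum_w[f\circ F_w]^2$. Now use \eqref{eq:mono}.
\end{proof}

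\begin{proposition}\label{prop:construct}
If $\sup_kQ_k<\infty$, then the conclusions of Theorem \ref{thm:main}(i) hold.
\end{proposition}

\begin{proof}
Let $\LIM$ be a Banach limit. For $f\in\cC$ define
\[
\cE^0(f)=\LIM_k\mathcal D_k(f),\qquad \cE(f)=\LIM_l\ \mu^{-l}\sum_{w\in W_l}\cE^0(f\circ F_w).
\]
By \eqref{eq:mono}, \eqref{eq:split} and Lemma \ref{lem:glue}, both quadratic forms are comparable to $[f]^2$. They are Markovian and invariant under the reflections. Their bilinear forms vanish on $(f,g)$ if $f$ is constant near the support of $g$. Shift invariance of $\LIM$ gives \eqref{eq:selfsim}.

The seminorm $[\,\cdot\,]$ is lower semicontinuous on $L^2(K,\nu)$, so $(\cE,\cC)$ is closable. Its closure $(\cE,\cF)$ is a local regular Dirichlet form by \cite[Theorems 3.1.1 and 3.1.2]{FOT11}. It is strongly local because $\cE(1)=0$. All $f\in\cF$ have $[f]<\infty$, hence $\cF\cap C(K)=\cC$. The assertion about the domain now follows from \eqref{eq:split} and Lemma \ref{lem:glue}. From \eqref{eq:selfsim} and the definition of energy measures,
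\[
\Gamma(f)=\mu^{-k}\sum_{w\in W_k}(F_w)_*\Gamma(f\circ F_w),\qquad f\in\cC .
\]

\emph{Poincar\'e inequality.} It suffices to consider $f\in\cC$, and by \eqref{eq:mono} we may assume $m^{-k-1}<r\le m^{-k}$ with $k\ge0$. Let $x\in K_w$, $w\in W_k$, and $V=\{v\in W_k:|v-w|_\infty\le1\}$. The cells with labels in $V$ cover $B(x,r)$ and lie in $B(x,3mr)$. The set $V$ is connected by Lemma \ref{lem:geom}. By \eqref{eq:mono} and \eqref{eq:glue},
\[
\int_{B(x,r)}|f-f_k(w)|^2\,d\nu\le CN^{-k}\sum_{v\in V}\cE(f\circ F_v)\le Cr^\beta\,\Gamma(f)(B(x,3mr)).
\]

\emph{Capacity bound.} Approximate $3x_i-1$ uniformly from $\cC$, average over the reflections in the other coordinates, and truncate. This gives $\chi_i\in\cC$ with values in $[0,1]$ which is invariant under $s_j$ for $j\ne i$, vanishes on $\{x_i=0\}$, and equals $1$ on $\{x_i=1\}$. Given $w\in W_k$, define $\varphi_{w,i}$ on the cell $K_v$ by
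\[
\varphi_{w,i}\circ F_v=\chi_i,\quad 1,\quad 1-\chi_i\qquad\text{if }v_i-w_i=-1,\ 0,\ 1,\text{ respectively},
\]
and by $0$ otherwise. The definitions agree on intersections of cells. The continuous function $\varphi_w=\min_i\varphi_{w,i}$ equals $1$ on $K_w$ and vanishes on $K_v$ if $|v-w|_\infty>1$. By Lemma \ref{lem:glue}, $\cE(\varphi_w)\le C\mu^{-k}$. Given $B(x,r)$, take the least $k$ with $m^{-k}\le r/4$. The maximum of the $\varphi_w$ over the boundedly many cells meeting $B(x,r)$ satisfies (Cap), as $\mu^{-k}\asymp r^{\alpha-\beta}$.

Theorem \ref{thm:EB} now yields \eqref{eq:HKE}. The upper bound in \eqref{eq:walkdim} follows by integration, since $|x_i-y_i|\le\varrho(x,y)^{\beta/\beta_i}$. For the lower bound choose a cell of level $k$ that contains $x$, with $m^{-k}\asymp t^{1/\beta}$ so small that $p_t(x,\cdot)\ge cN^k$ on it. On one of its subcells of level $k+2$ we have $|y_i-x_i|\ge m_i^{-k}/4\asymp t^{1/\beta_i}$.
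\end{proof}

\subsection{The converse}

\begin{proposition}\label{prop:converse}
Assume that $K$ carries a sub-Gaussian diffusion, and let $\mu=Nm^{-\beta}$. Then $M_k\le C\mu^k$ and $R_k\le C\mu^{-k}$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:EB}, (PI) and (Cap) hold. Apply (PI) to balls of radius comparable to $m^{-k}$ around pairs of neighboring cells. These balls have bounded overlap, so $E(f_k)\le C\mu^k\cE(f)$ for $f\in\cF$. By regularity there are $f^i\in\cF\cap C(K)$ with $f^i\le0$ on $\{x_i\le1/3\}$ and $f^i\ge1$ on $\{x_i\ge2/3\}$. For $k\ge1$, the weight $\sum_i|\nabla f^i_k|$ is a competitor for $M_k$. Hence $M_k\le C\mu^k$.

By (Cap) there are functions $0\le\varphi_w\le1$, $w\in W_k$, which equal $1$ on $K_w$, are supported within distance $Cm^{-k}$ of $K_w$, and have energy at most $C\mu^{-k}$. The functions $\tilde\varphi_w=\varphi_w/\sum_v\varphi_v$ obey the same energy bound. For $g$ on $W_k$ put $Tg=\sum_wg(w)\tilde\varphi_w$. Near $K_w$ we have $Tg-g(w)=\sum_v(g(v)-g(w))\tilde\varphi_v$, where only $v$ with $|v-w|_\infty\le C$ contribute. Strong locality and Lemma \ref{lem:geom} give
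\[
\cE(Tg)\le C\mu^{-k}E(g),\qquad \|Tg-g\|^2_{L^2(\nu)}\le CN^{-k}E(g),
\]
where $g$ is viewed as a step function. Since $\mu<N$, (PI) on the whole space implies $\Var g\le C\mu^{-k}E(g)$.

Now let $f$ be defined on a domino of depth $k$ in direction $j$. For $x\in W_k$ let $x^*$ be its mirror image in the other half, and put $g(x)=f(x)-f(x^*)$. Then $|\langle g\rangle|=|\Delta f|$. Both $E(g)$ and the sum of $g^2$ over the upper $j$-face are at most $2E(f)$. Define $G$ on $W_{k+1}$ as $g\circ\fold_k$ on the blocks $u\in D$ with $u_j=0$, and as $0$ on the others. Then
\[
|\Delta f|^2\le C\Var G\le C\mu^{-k}E(G)\le C\mu^{-k}E(f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (i) follows from Theorem \ref{thm:Q} and Proposition \ref{prop:construct}. If $K$ carries a sub-Gaussian diffusion, then $B_I(l)S_I(l)\le M_lR_l\le C$ by Proposition \ref{prop:converse}. Hence $\kappa\le1$, which proves (ii).
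\end{proof}

\section{Sponges of Menger type}\label{sec:menger}

Let $D$ be of Menger type. Assumptions \ref{ass:sym} and \ref{ass:edges} are clear. Inner coordinates of a digit can be moved out of the sets $H_i$ one at a time. Every axis-parallel line through a digit without inner coordinates lies in $D$. Hence $D$ is connected. If $|u-u'|_\infty\le1$, we pass from $u$ to $u'$ by changing first the coordinates that leave $H_i$ and last those that enter $H_i$. Thus $D$ is admissible.

\subsection{Cut conductances}

\begin{lemma}\label{lem:B}
For $\emptyset\ne I\subset[d]$ we have $\limsup_lB_I(l)^{1/l}\le\max_{i\in I}c_i(I)$. Moreover, $A_{\{i\}}(l)\le c_i([d])^l$ for every $i$.
\end{lemma}

\begin{proof}
Fix $i\in I$ and $\eps>0$, and let $t(z,a)$ be as in \eqref{eq:c} with $J=I$. The minimum of $\sum_at(z,a)\vartheta(a)^2$ over probability vectors $\vartheta$ is $(\sum_a1/t(z,a))^{-1}$. So there are strictly positive probability vectors $\vartheta_z$, unchanged under reflections of $z$, with
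\[
\sum_{z,a}t(z,a)\vartheta_z(a)^2\le c_i(I)+\eps .
\]
For strings of $l$ digits put $\vartheta_z(a)=\prod_n\vartheta_{z_n}(a_n)$. The weight $\xi(w)=\vartheta_{w_{I^c}}(w_i)$ on $W_l$ has $\|\xi\|^2\le(c_i(I)+\eps)^l$.

If $z$ and $z'$ are lattice neighbors, their digits agree before some position and are reflections of each other after it. Hence $\vartheta_z\le C_\eps\vartheta_{z'}$ whenever $|z-z'|_\infty\le1$, uniformly in $l$. Let $\gamma$ belong to the family defining $B_I(l)$ and meet both $i$-faces. Then $w_i$ takes all its values on $\gamma$, while $w_{I^c}$ stays within distance $1$ of a fixed $z$. Therefore $\xi(\gamma)\ge1/C_\eps$. Every member of the family meets both $i$-faces for some $i\in I$, so the first claim follows. For $I=[d]$ there is only one $z$ and all $t(z,a)$ are positive, so we may take $\eps=0$ and $C_\eps=1$.
\end{proof}

\subsection{Shorted resistances}
In Step 2 below we compare averages along polygonal chains of axis-parallel jumps. Such chains also underlie the Poincar\'e inequality in \cite{CKW19}.

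\begin{proposition}\label{prop:S}
Let $\emptyset\ne I\subsetneq[d]$ and $b=\min_{j\notin I}c_j(I\cup\{j\})$. Then $S_I(k)\le Cb^{-k}$.
\end{proposition}

\begin{proof}
Let $D_0$ be the set of digits with at most $p-1$ inner coordinates, and let $\omega$ be the uniform probability on $D_0$. Every axis-parallel line through a point of $D_0^k\subset W_k$ runs inside $W_k$ from face to face.

Fix $j\notin I$, put $J=I\cup\{j\}$ and $b_j=c_j(J)$. Let $L(z,a)\subset\Z^I$ be the layer of $D$ with $u_{J^c}=z$ and $u_j=a$, of cardinality $t(z,a)$. We only consider $z$ with at most $p-1$ inner coordinates, since the others contribute nothing to $b_j$. For such $z$, the layer $L(z,0)$ is connected and contains the corners of its box. We have $L(z,a)=L(z,0)$ for $a\notin H_j$, while for $a\in H_j$ the layer is a fixed nonempty subset of $L(z,0)$. Put $\sigma(z)=\sum_a1/t(z,a)$.

Define a probability $\zeta^j$ on $D$ as follows. Choose $z$ with probability $1/(b_j\sigma(z))$, set $u_j=0$, and choose $u_I$ uniformly in $L(z,0)$. We have $\sigma(z)\ge2/t(z,0)$. Also, for $a\in H_j$, we have $b_j\le\sum_zt(z,a)\le\#D_0/2$. Therefore
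\begin{align}\label{eq:norms}
\|\zeta^j\|^2\le\frac1{2b},\qquad\|\omega\|^2\le\frac1{2b},\qquad N\ge2b .
\end{align}
We denote by $\zeta^j_k$ and $\omega_k$ the product measures on $W_k=D^k$. The restriction of $f$ to a block $v$, translated to $W_k$, is written $f^v$. All functions $f$ in this proof are $I$-constant and satisfy $E(f)\le1$.

\textbf{Step 1:} We claim that for blocks $v$ and $v'=v+e_j$ of depth $k$,
\begin{align}\label{eq:ports}
|\zeta^j_k(f^v)-\zeta^j_k(f^{v'})|\le Cb^{-k/2}.
\end{align}
For strings $z$ and $a$ of $k$ digits, the corresponding layer of $W_k$ is $\prod_nL(z_n,a_n)$. We extend $t$ and $\sigma$ multiplicatively, so that still $\sigma(z)=\sum_a1/t(z,a)$. Let $\bar f(z,a)$ be the mean of $f^v$ over this layer.

The layers at heights $a$ and $a+1$ differ in at most one factor, say the $n$-th, and all later factors are of the form $L(z_{n'},0)$. If they differ, the larger layer has $n$-th factor $L(z_n,0)$. Once the first $n-1$ digits are fixed, that layer is connected in the directions $I$, so $f^v$ is constant on it. Its mean therefore equals the mean over the part facing the smaller layer. In both cases,
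\[
|\bar f(z,a+1)-\bar f(z,a)|^2\le\Big(\frac1{t(z,a)}+\frac1{t(z,a+1)}\Big)E_{z,a},
\]
where $E_{z,a}$ is the energy of the edges between the two layers. Summing over $a$ gives
\[
|\bar f(z,m_j^k-1)-\bar f(z,0)|^2\le2\sigma(z)\sum_aE_{z,a}.
\]
Average the square roots with the weights $1/(b_j^k\sigma(z))$, which sum to $1$. By the Cauchy--Schwarz inequality, moving $\zeta^j_k$ from the lower to the upper $j$-face changes the integral of $f^v$ by at most $(2b_j^{-k})^{1/2}$. The remaining unit step into the block $v'$ changes it by at most $\|\zeta^j_k\|\le b^{-k/2}$. This proves \eqref{eq:ports}.

\textbf{Step 2:} Let $Y_k<\infty$ be the supremum of $|\zeta^j_k(f)-\omega_k(f)|$ over $j\notin I$ and all $f$ on $W_k$ as above. We claim that $Y_k\le Cb^{-k/2}$.

Let $f$ be defined on $W_{l+k}$. For $v\in W_l$ put $G(v)=\omega_k(f^v)$ and $e(v)=E(f^v)^{1/2}$, so that $\|e\|\le1$. If $v,v'$ are the ends of an axis-parallel segment in $W_l$, then
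\begin{align}\label{eq:jump}
|G(v)-G(v')|\le Y_k\big(e(v)+e(v')\big)+C_lb^{-k/2}.
\end{align}
For a direction outside $I$ this follows from \eqref{eq:ports}. For a direction in $I$ the left-hand side vanishes, since $f$ is constant along the lines through $D_0^k$. Note that $Y_k$ enters only at the two ends of the segment.

Fix $j\notin I$. For $1\le n\le l$ and $u\in D$ consider the probability
\[
\eta_{n,u}=(\zeta^j)^{\otimes(n-1)}\otimes\delta_u\otimes\omega^{\otimes(l-n)}
\]
on $W_l$. By \eqref{eq:norms}, $\|\eta_{n,u}\|\le C(2b)^{-l/2}$. If $u\sim u'$, then $\eta_{n,u'}$ is a translate of $\eta_{n,u}$. Each point of the support is joined to its translate by an axis-parallel segment in $W_l$, because its last $l-n$ digits lie in $D_0$. Hence \eqref{eq:jump} gives
\[
|\eta_{n,u}(G)-\eta_{n,u'}(G)|\le C(2b)^{-l/2}Y_k+C_lb^{-k/2}.
\]
As $D$ is connected, this extends to all $u,u'\in D$. We may thus replace the factors of $\zeta^j_l$ by $\omega$ one at a time, starting with the last, at this cost for each factor. Furthermore, $\omega_l(G)=\omega_{l+k}(f)$ and $|\zeta^j_{l+k}(f)-\zeta^j_l(G)|\le Y_k\|\zeta^j_l\|$. We conclude that
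\[
Y_{l+k}\le Cl\,(2b)^{-l/2}Y_k+C_lb^{-k/2}.
\]
Fix $l$ with $Cl\,2^{-l/2}\le1/2$. It follows that $b^{k/2}Y_k$ is bounded.

\textbf{Step 3:} By Steps 1 and 2, any two neighboring blocks $v,v'$ of depth $k$ satisfy
\begin{align}\label{eq:omega}
|\omega_k(f^v)-\omega_k(f^{v'})|^2\le Cb^{-k}E(f|_{v\cup v'}).
\end{align}
It remains to replace $\omega_k$ by the mean. Let $f$ be defined on $W_k$, and let $U$ be the uniform probability on $D$. Apply \eqref{eq:omega} at depth $k-n$ inside each block $w\in W_{n-1}$. This shows that the integrals of $f$ against $U^{\otimes n}\otimes\omega^{\otimes(k-n)}$ and $U^{\otimes(n-1)}\otimes\omega^{\otimes(k-n+1)}$ differ by at most
\[
Cb^{-(k-n)/2}N^{-(n-1)}\sum_{w\in W_{n-1}}E(f^w)^{1/2}\le Cb^{-k/2}(b/N)^{n/2}.
\]
Since $N\ge2b$, summation over $n$ gives $|\langle f\rangle-\omega_k(f)|\le Cb^{-k/2}$. Together with \eqref{eq:omega}, this proves the proposition.
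\end{proof}

\subsection{A strict inequality}

\begin{lemma}\label{lem:strict}
For every $i\in[d]$ and $k\ge0$,
\[
P_i(k+1)\ge c_i(\{i\})P_i(k)+\frac{c}{R_k}.
\]
\end{lemma}

\begin{proof}
We have $c_i(\{i\})=r/m_i$, where $r$ is the number of full lines of $D$ in direction $i$. Let $f$ be optimal for $P_i(k+1)$, and let $\tau$ be the translation by $m_i^ke_i$. Each full line yields a copy of $W_k+\Z m_i^ke_i$ in the domain of $f$. On these copies put
\[
f^*=\frac1{m_i}\sum_{n=0}^{m_i-1}\Big(f\circ\tau^n-\frac n{m_i}\Big).
\]
Then $f^*\circ\tau=f^*+1/m_i$. The gradient of $f^*$ is the orthogonal projection of that of $f$ onto the $\tau$-invariant fields. Over one period of $f$, the energy of $f^*$ on each copy is at least $P_i(k)/m_i$. Hence
\[
P_i(k+1)\ge\frac r{m_i}P_i(k)+\Xi,
\]
where $\Xi$ is the energy per period of $f-f^*$ on the copies plus that of $f$ on all other edges.

Since $p\le d-1$, there is $u\in D$ with $u_i=m_i-1$ and exactly $p$ inner coordinates, one of which is $u_j=\min H_j$. Put $v=u-e_j$. The blocks $v$ and $v+e_i$ belong to a full line. The blocks $u$ and $u+e_i$ lie in the domain of $f$, but not in a full line. Let $g=f\circ\tau-f$ on the domino formed by $v$ and $u$. On the block $v$ we have $g=1/m_i+(f-f^*)\circ\tau-(f-f^*)$. Thus $E(g)\le C\Xi$. Apply the definition of $R_k$ to $g$, to $f-f^*$ on the blocks $v,v+e_i$, and to $f$ on the blocks $u,u+e_i$. For the block means of $g$ this gives
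\[
|\langle g\rangle_v-\langle g\rangle_u|^2+|\langle g\rangle_v-1/m_i|^2+|\langle g\rangle_u|^2\le CR_k\Xi .
\]
Hence $\Xi\ge c/R_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:menger}]
Part (i) follows from Lemma \ref{lem:B} and Proposition \ref{prop:S}. In the situation of (ii), Proposition \ref{prop:converse} and Lemma \ref{lem:basic}(iii) give $P_i(k)\asymp\mu^k\asymp1/R_k$ for all $i$. Since $P_j(k)\le CA_{\{j\}}(k)\le Cc_j([d])^k$, we get $\mu\le c_j([d])$. If $c_i(\{i\})\ge\mu$, Lemma \ref{lem:strict} would imply $\mu^{-k}P_i(k)\to\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:plane}]
By Theorems \ref{thm:main} and \ref{thm:menger}, existence is equivalent to the two inequalities $c_1(\{1\})<c_2([2])$ and $c_2(\{2\})<c_1([2])$. From \eqref{eq:c},
\[
c_1(\{1\})=\frac{m_2-h_2}{m_1},\qquad \frac1{c_2([2])}=\frac{m_2-h_2}{m_1}+\frac{h_2}{m_1-h_1},
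\]
and likewise with the indices exchanged.
\end{proof}

\section{Examples}\label{sec:examples}

If $\#H_i=hm_i$ for all $i$, with a common $h\in(0,1)$, then \eqref{eq:c} takes the form
\[
c_i(J)=\frac{m_1\cdots m_d}{m_i^2}\,a_{|J|},
\]
where $a_1,\dots,a_d$ depend only on $d$, $p$ and $h$. Put $\Theta=(\max_im_i/\min_im_i)^2$. By Theorems \ref{thm:main} and \ref{thm:menger}, a sub-Gaussian diffusion exists if $\Theta<\min_sa_{s+1}/a_s$, and none exists if $\Theta\ge a_d/a_1$.

\subsection{Planar carpets}
For the $5\times6$ grid with a central $1\times4$ hole, the two products in Corollary \ref{cor:plane} are $14/25$ and $7/9$, so the diffusion exists. For the $4\times5$ grid with a central $2\times3$ hole, the first product is exactly $1$, so there is none. For $h=1/3$ we have $(a_1,a_2)=(2/3,6/7)$, and the exact condition is $\Theta<9/7$. It holds for the $24\times27$ grid and fails for the $21\times24$ grid.

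\subsection{Self-affine Menger sponges}
For $d=3$, $p=1$ and $h=1/3$ we have $(a_1,a_2,a_3)=(4/9,4/7,2/3)$. The diffusion exists if $\Theta<7/6$ and does not exist if $\Theta\ge3/2$. The grids $39\times39\times42$ and $75\times78\times81$ satisfy the first condition. For both, $\mu>1$ by Theorem \ref{thm:menger}(ii), so the spectral dimension $2\alpha/\beta$ exceeds $2$. For the second grid, the three walk dimensions in \eqref{eq:walkdim} are distinct.

\subsection{Carpets in arbitrary dimension}
For $p=d-1$ one removes the set $H_1\times\dots\times H_d$, and
\[
a_s=1-\frac{h^d}{1-h^{s-1}(1-h)},\qquad s=1,\dots,d .
\]
This sequence is strictly increasing. So for every $d\ge2$ and every rational $h\in(0,1)$, the diffusion exists whenever the ratios $m_i/m_j$ are sufficiently close to $1$. In particular, there are examples with $d$ distinct contraction ratios in every dimension.

\end{document}
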